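\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bK}{\mathbf{K}}

\title{A King for Everyone in $n^{7/5+o(1)}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A \emph{king} of a tournament reaches every other vertex by a directed path of length at most two. Shen, Sheng and Wu [SICOMP'03] showed that the number of deterministic edge queries needed to find one lies between $\Omega(n^{4/3})$ and $O(n^{3/2})$. Ismaili Alaoui, Lachish and Mande [arXiv'26] recently showed that $O_\varepsilon(n^{4/3})$ queries suffice if a fixed fraction $\varepsilon$ of the vertices may be missed. Their argument uses sparse regularity and leaves the bounds for exact kings unchanged.

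We give a deterministic algorithm that finds an exact king using $n^{7/5+o(1)}$ queries. We also find a vertex that misses at most an $\varepsilon$-fraction using $O(n^{4/3}\varepsilon^{-1/3-o(1)})$ queries, uniformly in $n$ and $\varepsilon$.

Both results follow from a greedy procedure which only asks queries that make progress whichever way they are answered. Such queries exist by a new quantitative form of a two-tournament theorem of Afek, Gafni and Linial [arXiv'19].
\end{abstract}

\tableofcontents

\section{Introduction}

In a \emph{tournament}, every two distinct vertices $u,v$ are joined by exactly one of the arcs $u\to v$ and $v\to u$. If $u\to v$, then $u$ \emph{beats} $v$. A vertex \emph{controls} the other vertices that it reaches along at most two arcs, and it is a \emph{king} if it controls all of them. Landau~\cite{Lan53} showed that a king always exists. We consider deterministic algorithms that know the vertex set and pay one query to learn the direction of one arc. All other computation is free.

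Shen, Sheng and Wu~\cite{SSW03} proved that finding a king among $n$ vertices takes $\Omega(n^{4/3})$ queries and can be done with $O(n^{3/2})$ (see also~\cite{AFHN16}). To our knowledge, neither exponent has moved since. This paper addresses the following question.

\medskip
\centerline{\textit{Can a king be found with polynomially fewer than $n^{3/2}$ queries?}}

\subsection{Exact kings, approximate kings and our results}

A \emph{$\delta$-king} controls at least $\delta(n-1)$ vertices. Biswas, Jayapaul, Raman and Satti~\cite{BJRS22} found a $\frac12$-king with $O(n^{4/3})$ queries. Lachish, Reidl and Trehan~\cite{LRT22} reached $\frac12+\frac2{17}$ at an extra polylogarithmic cost. Most recently, Ismaili Alaoui, Lachish and Mande~\cite{ILM26} found a $(1-\varepsilon)$-king with $O_\varepsilon(n^{4/3})$ queries for each fixed $\varepsilon>0$. Their constant depends on $\varepsilon$ through a regularity lemma, and they obtain no new bound for $\varepsilon=0$.

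To state our bounds, for $t\ge16$ put
\[
\psi(t)=\exp\sqrt{\ln t\cdot\ln\ln t}.
\]
This function grows faster than every power of $\ln t$ and slower than every positive power of $t$. All implied constants below are absolute.

\begin{theorem}[Main]\label{thm:main}
A deterministic algorithm finds a king in an $n$-vertex tournament using $n^{7/5}\psi(n)^{O(1)}=n^{7/5+o(1)}$ queries.
\end{theorem}

\begin{theorem}\label{thm:approx}
For all $n$ and all $\varepsilon\in(0,1)$, a deterministic algorithm finds a $(1-\varepsilon)$-king in an $n$-vertex tournament using $n^{4/3}\varepsilon^{-1/3}\psi(16/\varepsilon)^{O(1)}$ queries.
\end{theorem}

\noindent Theorem~\ref{thm:approx} contains the main theorem of~\cite{ILM26}, makes its dependence on $\varepsilon$ polynomial, and allows $\varepsilon$ to decrease with $n$. Theorem~\ref{thm:main} places the exponent for exact kings between $4/3$ and $7/5$. We do not close this remaining gap.

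\subsection{Overview of our approach}

We suppress subpolynomial factors here. The algorithm has three phases, governed by a density $p$ and an error $\beta$.

\begin{enumerate}
\item \textit{The template.} We query a fixed graph of density $p$, at a cost of $pn^2$. From the answers we select a \emph{panel} $Q$ of $1/(p\beta)$ vertices. Its defining feature is that any $1/p$ of its members whose template arcs cover almost all of $Q$ also cover all but $\beta n$ vertices of the tournament.

\item \textit{The duels.} Each $x\in Q$ keeps the set $U(x)$ of panel members that it has not yet been seen to reach. While all these sets are large, we find $x,y\in Q$ such that the template arcs leaving $y$ cover a $p$-fraction of $U(x)$, and those leaving $x$ cover a $p$-fraction of $U(y)$. We query this pair. Whoever wins gains the loser as an intermediary, so its own set shrinks by a factor $1-p$. No vertex can win more than $1/p$ times, so this phase costs $1/(p^2\beta)$.

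\item \textit{The leftovers.} We now have a vertex $w$ that misses at most $\beta n$ vertices and uses only $1/p$ intermediaries. Comparing the missed vertices with the intermediaries costs $\beta n/p$, and reduces the problem to a tournament on at most $\beta n$ vertices.
\end{enumerate}

\noindent The first two costs balance at $n^{4/3}\beta^{-1/3}$. All three equal $n^{7/5}$ when $p=n^{-3/5}$ and $\beta=n^{-1/5}$.

The difficulty is to show that a suitable duel always exists. We deduce this from a \emph{crossing theorem} (Theorem~\ref{thm:crossing}). Give each vertex $x$ of an $N$-vertex tournament an arbitrary probability distribution $\mu_x$ on the vertices. Then there are $x,y$ such that the closed out-neighbourhood of each has mass at least $N^{-o(1)}$ under the distribution of the other.

\subsection{Comparison with related work}

Starting from a sparse template and then concentrating on a small vertex set is the idea of Lachish et al.~\cite{LRT22}, and it is also the framework of~\cite{ILM26}. Both papers can query every pair in that small set in a single batch. Our second phase is adaptive and queries only about a $\beta$-fraction of the pairs. It needs no regularity lemma.

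Our last phase uses the familiar fact that a vertex beating $w$ and all of its intermediaries inherits everything that $w$ controls through them. This fact underlies the algorithm of~\cite{SSW03}. The concluding section of~\cite{ILM26} proposes it as a way to turn an approximate king into an exact one once $O(n^{2/3})$ vertices remain. We can use it with $n^{4/5}$ vertices remaining because our approximate king has so few intermediaries.

Afek, Gafni and Linial~\cite{AGL19} proved that for any tournaments $T_1,T_2$ on one vertex set, some vertex reaches all others by an arc of $T_1$, an arc of $T_2$, or an arc of $T_1$ followed by an arc of $T_2$. Its relevance to king finding was discovered in~\cite{ILM26}. Applied to a heaviest point of each $\mu_x$, it gives the crossing theorem with $1/N$ in place of $N^{-o(1)}$. That is too weak for our purposes, and we prove the stronger bound by a different argument.

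\subsection{Related notions and other models}

Suppose that comparisons between numbers are adversarial whenever the numbers differ by at most $\Delta$. A king of the comparison tournament is then within $2\Delta$ of the maximum. Theorem~\ref{thm:main} therefore also improves the $O(n^{3/2})$ bound of Ajtai, Feldman, Hassidim and Nelson~\cite{AFHN16} for this task. Randomised algorithms can find a king with $O(n)$ queries~\cite{AGNS24}; see~\cite{MPS23} for the randomised and quantum models.

\subsection{Outline}

Section~\ref{s:prelims} fixes notation. Section~\ref{s:tools} sets out the structural tools, and Section~\ref{s:algorithm} derives both theorems from them. The crossing theorem is proved in Section~\ref{s:proofs}. Section~\ref{s:conclusion} discusses what remains open.

\section{Preliminaries}\label{s:prelims}

The input tournament is $T$, and its vertex set is $V$, with $|V|=n$. In an oriented graph $D$, we write $N_D^+(v)$ for the out-neighbourhood of $v$. For a vertex set $S$, its closed out-neighbourhood is $N_D^+[S]=S\cup\bigcup_{v\in S}N_D^+(v)$. We abbreviate $N_D^+[\{v\}]$ to $N_D^+[v]$.

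\begin{definition}[Complete relation]
A \emph{complete relation} on a finite non-empty set $W$ assigns a set $\Gamma(x)\subseteq W$ to each $x\in W$, so that for all $x,y\in W$ we have $y\in\Gamma(x)$ or $x\in\Gamma(y)$. In particular, $x\in\Gamma(x)$.
\end{definition}

\noindent The closed out-neighbourhoods in a tournament are an example. We use the following standard inequalities.
\begin{itemize}
\item (Chernoff) A binomial variable with mean $\lambda$ is at most $\lambda/2$ with probability at most $e^{-\lambda/8}$.
\item (Hoeffding) The frequency of an event in $m$ independent trials differs from its probability by more than $a$ with probability at most $2e^{-2ma^2}$.
\item (Pinsker) Two distributions at total variation distance $d$ have relative entropy at least $2d^2$, measured in nats.
\end{itemize}
We also use the theorem of~\cite{SSW03} that a king of an $m$-vertex tournament can be found deterministically with $O(m^{3/2})$ queries.

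\section{Structural Tools}\label{s:tools}

\subsection{Crossing pairs}

\begin{theorem}[Crossing theorem]\label{thm:crossing}
There is a constant $C>0$ such that the following holds for all sufficiently large $N$. Let $\Gamma$ be a complete relation on a set $W$ with $|W|\le N$, and let $\mu_x$ be a probability distribution on $W$ for each $x\in W$. Then there are $x,y\in W$, not necessarily distinct, with
\[
\mu_x(\Gamma(y))\ge\psi(N)^{-C}\qquad\text{and}\qquad\mu_y(\Gamma(x))\ge\psi(N)^{-C}.
\]
\end{theorem}

\noindent For uniform distributions on large sets, the dependence on $|W|$ can be removed.

\begin{lemma}[Crossing for large sets]\label{lem:large}
Let $\beta>0$ be sufficiently small and put $F=\psi(1/\beta)^{3C+1}$. Let $\Gamma$ be a complete relation on $W$, and for each $x\in W$ let $U(x)\subseteq W$ have size at least $\beta|W|/4$. Then there are $x,y\in W$ with
\[
|U(x)\cap\Gamma(y)|\ge|U(x)|/F\qquad\text{and}\qquad|U(y)\cap\Gamma(x)|\ge|U(y)|/F.
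\]
\end{lemma}

\noindent Both statements are proved in Section~\ref{s:proofs}.

\subsection{Building the template graph and the panel}

Fix a constant $\beta_0\in(0,1/16]$ such that, for all $\beta\le\beta_0$, Lemma~\ref{lem:large} applies and
\begin{equation}\label{eq:F}
40\ln(4eF/\beta)\le F,\qquad 8F^3\beta\le1 .
\end{equation}
This is possible by the growth rate of $\psi$. Note that $F\ge40$. Given $n^{-1/5}\le\beta\le\beta_0$, set
\[
p=(\beta n^2)^{-1/3},\qquad s=\lceil F^2/p\rceil,\qquad q=4Fs/\beta .
\]
Then $p\le1$ and $s\le2F^2/p$. Also $q/n\le8F^3\beta^{-2/3}n^{-1/3}\le8F^3\beta\le1$, and $eq/s\le e^{F/40}$ by~\eqref{eq:F}.

\begin{definition}[Panel]
Let $D$ be an orientation of a graph $G$ on $V$. A set $Q\subseteq V$ is a \emph{panel} for $D$ if it has the following properties.
\begin{enumerate}
\item $|Q|\le2q$.
\item Any two disjoint $s$-subsets of $Q$ are joined by at least $ps^2/2$ edges of $G$.
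\item If $S\subseteq Q$, $|S|\le s$ and $|Q\setminus N_D^+[S]|<\beta q/2$, then $|V\setminus N_D^+[S]|\le\beta n$.
\end{enumerate}
\end{definition}

\noindent Property~3 with $S=\emptyset$ shows that a panel is non-empty. We obtain this property by the standard sample-compression argument~\cite{LW86}.

\begin{lemma}[Template graph]\label{lem:template}
There is a graph $G$ on $V$ with at most $2pn^2$ edges such that every orientation of $G$ has a panel.
\end{lemma}

\begin{proof}
Let $G$ contain each edge independently with probability $p$. Independently, let $Q$ contain each vertex independently with probability $q/n$. By Chernoff's bound and a union bound, Property~2 fails with probability at most
\[
\binom ns^2\Bigl(\frac qn\Bigr)^{2s}e^{-ps^2/8}\le\Bigl(\frac{eq}s\Bigr)^{2s}e^{-sF^2/8}\le e^{s(F/20-F^2/8)}<\frac1{16}.
\]
Two applications of Markov's inequality let us fix a graph $G$ with at most $2pn^2$ edges for which Property~2 fails with probability at most $1/4$ over the choice of $Q$.

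Now fix any orientation $D$ of $G$. Consider $S\subseteq V$ with $|S|\le s$ and $|V\setminus N_D^+[S]|>\beta n$. The events $S\subseteq Q$ and $|Q\setminus N_D^+[S]|<\beta q/2$ depend on disjoint sets of vertices, so both occur with probability at most $(q/n)^{|S|}e^{-\beta q/8}$. Hence Property~3 fails with probability at most
\[
e^{-\beta q/8}\sum_{i=0}^s\frac{q^i}{i!}\le e^{-Fs/2}\Bigl(\frac{eq}s\Bigr)^s<\frac18 .
\]
Property~1 fails with probability at most $1/2$ by Markov's inequality. As $\frac14+\frac18+\frac12<1$, a panel exists.
\end{proof}

\subsection{Panels hide a useful duel}

Let $Q$ be a panel for $D$, and suppose that each $x\in Q$ has a set $U(x)\subseteq Q$. We say that $z$ \emph{helps} $x$ if
\[
|N_D^+(z)\cap U(x)|>\frac p{20F}\,|U(x)| .
\]

\begin{lemma}[Mutual help]\label{lem:help}
If $|U(x)|\ge\beta q/2$ for every $x\in Q$, then there are $x,y\in Q$, not necessarily distinct, that help each other.
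\end{lemma}

\begin{proof}
Suppose not, and let $\Gamma(x)$ consist of the members of $Q$ that do not help $x$. Then $\Gamma$ is a complete relation on $Q$. By Property~1, every $U(x)$ has size at least $\beta|Q|/4$. Let $x,y$ be given by Lemma~\ref{lem:large}, and put
\[
X=U(x)\cap\Gamma(y),\qquad Y=U(y)\cap\Gamma(x).
\]
No member of $X$ helps $y$, and $Y\subseteq U(y)$. So the number of arcs of $D$ from $X$ to $Y$ is at most $|X|\,p|U(y)|/(20F)\le p|X||Y|/20$. The same bound holds from $Y$ to $X$. Thus at most a $p/10$ fraction of the pairs in $X\times Y$ are adjacent in $G$.

On the other hand, $|X|,|Y|\ge\beta q/(2F)=2s$. Any $2s$-sets $X_0\subseteq X$ and $Y_0\subseteq Y$ contain disjoint $s$-subsets. By Property~2, at least a $p/8$ fraction of the pairs in $X_0\times Y_0$ are adjacent. Averaging over $X_0$ and $Y_0$ gives the same lower bound for $X\times Y$, a contradiction.
\end{proof}

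\section{Algorithm}\label{s:algorithm}

Let $n^{-1/5}\le\beta\le\beta_0$. The first two phases are as follows.

\begin{enumerate}
\item Query the edges of the graph $G$ from Lemma~\ref{lem:template}, and let $D$ be the resulting orientation. Choose a panel $Q$ for $D$. This choice needs no queries.

\item Set $S(x)=\{x\}$ for each $x\in Q$, and maintain $U(x)=Q\setminus N_D^+[S(x)]$. While $|U(x)|\ge\beta q/2$ for all $x\in Q$, choose $x,y\in Q$ that help each other and query this pair. If $x\to y$, add $y$ to $S(x)$. Otherwise, add $x$ to $S(y)$.
\end{enumerate}

\noindent When the loop stops, output a vertex $w\in Q$ with $|U(w)|<\beta q/2$, together with $S=S(w)$.

\subsection{Proof of correctness and query complexity}

\begin{proposition}\label{prop:core}
The two phases use $O(F^5n^{4/3}\beta^{-1/3})$ queries. Their output satisfies
\[
w\in S\subseteq N_T^+[w],\qquad |S|\le2F^2\beta^{1/3}n^{2/3},\qquad |V\setminus N_D^+[S]|\le\beta n .
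\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:help} supplies a pair in every iteration. Its two vertices are distinct: since $x\in S(x)$, no arc of $D$ goes from $x$ to $U(x)$, so $x$ does not help itself.

The loser of a duel helps the winner. Hence a vertex $x$ that has won $t$ duels has $|U(x)|\le2q\,e^{-tp/(20F)}$. If the loop is still running, this quantity is at least $\beta q/2$, and~\eqref{eq:F} gives
\[
t\le\frac{20F\ln(4/\beta)}p\le\frac{F^2}{2p}.
\]
The loop therefore stops, and at that point $|S(x)|\le F^2/(2p)+2\le s$ for every $x$. Property~3 gives $|V\setminus N_D^+[S]|\le\beta n$. The inclusions $w\in S\subseteq N_T^+[w]$ hold by construction. The number of queries is at most
\[
2pn^2+|Q|s\le2pn^2+\frac{32F^5}{p^2\beta}=(2+32F^5)\,n^{4/3}\beta^{-1/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\ge\beta_0^{-5}$. Apply Proposition~\ref{prop:core} with $\beta=n^{-1/5}$, using $O(F^5n^{7/5})$ queries. The set $R=V\setminus N_D^+[S]$ has at most $n^{4/5}$ vertices, and $|S|\le2F^2n^{3/5}$.

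In the third phase, query all pairs between $R$ and $S$. This takes at most $2F^2n^{7/5}$ queries. Let $B$ be the set of vertices in $R$ that beat every member of $S$. Then
\begin{equation}\label{eq:outside}
V\setminus B\subseteq N_T^+[S].
\end{equation}
If $B$ is empty, then $w$ is a king, because $S\subseteq N_T^+[w]$. Otherwise, find a king $w'$ of the subtournament on $B$ by the algorithm of~\cite{SSW03}, using $O(n^{6/5})$ queries. Since $w'$ beats all of $S$, it controls $V\setminus B$ by~\eqref{eq:outside}. So $w'$ is a king of $T$. Finally, $F=\psi(n)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Assume that $n\ge2$, and put $\beta=\min\{\beta_0,\varepsilon/2\}$. If $\beta\ge n^{-1/5}$, apply Proposition~\ref{prop:core}. The vertex $w$ controls every other member of $N_D^+[S]$, so it misses at most $\varepsilon n/2\le\varepsilon(n-1)$ vertices. If instead $n<\beta^{-5}$, find an exact king by Theorem~\ref{thm:main}. This costs at most $n^{4/3}\beta^{-1/3}\psi(\beta^{-5})^{O(1)}$ queries. In both cases the cost is $n^{4/3}\varepsilon^{-1/3}\psi(16/\varepsilon)^{O(1)}$.
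\end{proof}

\subsection{An extension to two tournaments}

The first two phases never use the fact that the template and the duels come from the same tournament. Querying the template in $T_2$ and the duels in $T_1$ gives the following strengthening of the two-tournament corollary of~\cite{ILM26}.

\begin{corollary}
Let $n$ be sufficiently large and $2n^{-1/5}\le\varepsilon<1$. Given tournaments $T_1,T_2$ on $V$, one can deterministically find a vertex that reaches at least $(1-\varepsilon)(n-1)$ others in the sense of~\cite{AGL19}, using $n^{4/3}\varepsilon^{-1/3}\psi(16/\varepsilon)^{O(1)}$ queries.
\end{corollary}

\noindent The same greedy procedure shows that the theorem of~\cite{AGL19} needs very few intermediaries.

\begin{corollary}
For any tournaments $T_1,T_2$ on $V$, there are $w\in V$ and $S\subseteq N_{T_1}^+[w]$ with $N_{T_2}^+[S]=V$ and $|S|\le\psi(n)^{O(1)}$.
\end{corollary}

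\begin{proof}
Assume that $n$ is large. Start with $S(x)=\{x\}$, and maintain $U(x)=V\setminus N_{T_2}^+[S(x)]$. While no $U(x)$ is empty, apply Theorem~\ref{thm:crossing} with $\Gamma(x)=N_{T_2}^+[x]$ and $\mu_x$ uniform on $U(x)$. The resulting vertices are distinct, as $U(x)\cap\Gamma(x)=\emptyset$. Add the loser in $T_1$ to the winner's set $S(\cdot)$. Each win removes at least a $\psi(n)^{-C}$ fraction of the winner's set $U(\cdot)$, so nobody wins more than $\psi(n)^C\ln n+1$ times.
\end{proof}

\section{Proofs of the Structural Tools}\label{s:proofs}

\subsection{Proof of Theorem~\ref{thm:crossing}: crossing pairs}

Fix $W$ and $\Gamma$, assume that $N$ is sufficiently large, and put $L=\ln N$ and $h=\lceil32L\rceil$.

Here is a sketch. Suppose that no crossing pair exists, and regard $(\mu_x)$ as a random walk. We first show that a walk from $x$ cannot be steered to end in $\Gamma(x)$. For short walks, this follows by comparing one walk with the time reversal of another. For long walks, we repeatedly compress many steps into one, losing only a polylogarithmic factor each time. We then build a sequence in which, at a typical time scale, later points usually lie outside $\Gamma$ of earlier points. An entropy argument shows that this needs more than $N$ points.

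\paragraph{Kernels and costs.}
A \emph{kernel} $K$ assigns a distribution $K_u$ on $W$ to each $u\in W$. A pair of kernels $(K,K')$ is \emph{$\delta$-compatible} if, for all $x,y\in W$,
\[
K_x(\Gamma(y))\le\delta\qquad\text{or}\qquad K'_y(\Gamma(x))\le\delta .
\]
Two sequences of kernels $\bK=(K^1,\dots,K^t)$ and $\bK'=(K'^1,\dots,K'^t)$ are \emph{$\delta$-compatible} if $(K^j,K'^{\,t+1-j})$ is $\delta$-compatible for every $j$. Let $R(\bK,x)$ be the set of endpoints $u_t$ of sequences $x=u_0,u_1,\dots,u_t$ with $K^j_{u_{j-1}}(u_j)>0$ for all $j$.

Given $\bK$ and $E\subseteq W$, define costs backwards in time. Let $c_t(u,E)$ be $0$ if $u\in E$ and $\infty$ otherwise, and let
\[
c_{j-1}(u,E)=\min_{Z\subseteq W:\;K^j_u(Z)>0}\Bigl(\frac1{K^j_u(Z)}+\max_{v\in Z}c_j(v,E)\Bigr).
\]
If $c_0(x,E)<\infty$, the \emph{steered walk} from $x$ to $E$ is defined as follows. When it is at $u$ at time $j-1$, it takes a minimising set $Z$ and moves according to $K_u^j$ conditioned on $Z$. The \emph{price} of this step is $1/K_u^j(Z)$. Conditioning multiplies the probability of any event by at most the price. The walk always ends in $E$, and its prices always sum to at most $c_0(x,E)$.

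A single step may have to pay about $k$ to choose among $k$ destinations. The next lemma shows that $k$ steps together need not pay much more.

\begin{lemma}[A cheap destination]\label{lem:cheap}
Let $\bK$ have length $t\le k$. If the sets $E_1,\dots,E_k$ cover $R(\bK,x)$, then $c_0(x,E_i)\le12k\ln(2k)$ for some $i$.
\end{lemma}

\begin{proof}
Put $\phi_j(u,i)=\exp(-c_j(u,E_i)/(2k))$ and $\Phi_j(u)=\sum_i\phi_j(u,i)$. Fix $j\ge1$ and $u$, and draw $v$ from $K_u^j$. We claim that for all $i$ and all $\sigma>0$,
\begin{equation}\label{eq:tail}
\Pr\bigl[\phi_j(v,i)>e^\sigma\phi_{j-1}(u,i)\bigr]\le\frac1{2k\sigma}.
\end{equation}
Let $Z$ be the set of such $v$, and suppose that $K_u^j(Z)>0$. Then $c_{j-1}(u,E_i)$ is finite, and $c_j(v,E_i)<c_{j-1}(u,E_i)-2k\sigma$ for all $v\in Z$. Using $Z$ in the definition of $c_{j-1}$ gives $1/K_u^j(Z)\ge2k\sigma$. This proves~\eqref{eq:tail}.

Let $H$ be the event that $\phi_j(v,i)\le e\,\phi_{j-1}(u,i)$ for all $i$. By~\eqref{eq:tail} with $\sigma=1$, we have $\Pr[H]\ge1/2$. For an index $i$ with $\phi_{j-1}(u,i)>0$, let $\xi$ be the positive part of $\ln(\phi_j(v,i)/\phi_{j-1}(u,i))$. On $H$ we have $\xi\le1$, and hence $e^\xi\le1+2\xi$. By~\eqref{eq:tail},
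\[
\E[\xi\mid H]\le2\int_0^1\min\Bigl\{1,\frac1{2k\sigma}\Bigr\}\,d\sigma=\frac{1+\ln(2k)}k .
\]
Indices with $\phi_{j-1}(u,i)=0$ contribute nothing to $\Phi_j(v)$ on $H$. So some $v$ in the support of $K_u^j$ satisfies
\[
\Phi_j(v)\le\Bigl(1+\frac{2(1+\ln(2k))}k\Bigr)\Phi_{j-1}(u).
\]
Starting at $x$ and making $t\le k$ such moves, we arrive at $u_t\in R(\bK,x)$ with $\Phi_t(u_t)\le4e^2k^2\Phi_0(x)$. As $u_t$ lies in some $E_i$, we have $\Phi_t(u_t)\ge1$. Therefore $\phi_0(x,i)\ge1/(4e^2k^3)$ for some $i$, and $c_0(x,E_i)\le2k(2+\ln(4k^3))\le12k\ln(2k)$.
\end{proof}

\noindent Say that a kernel $J$ \emph{compresses} $\bK$ if $J_x$ is supported on $R(\bK,x)$ for every $x$.

\begin{lemma}[Compression]\label{lem:compress}
Let $k>L$ be an integer with $24\delta k\ln(2k)<1$. Any two $\delta$-compatible sequences $\bK,\bK'$ of length $1\le t\le k$ have compressions $J,J'$ such that $(J,J')$ is $(L/k)$-compatible.
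\end{lemma}

\begin{proof}
Call $E$ \emph{cheap} for $(\bK,x)$ if $c_0(x,E)\le12k\ln(2k)$. Start with the set $R(\bK,x)$. As long as some set that is not cheap contains more than an $L/k$ fraction of the remaining points, delete those points. There are at most $k$ deletions, because $N(1-L/k)^k<1$. By Lemma~\ref{lem:cheap}, some points survive. Let $J_x$ be uniform on the survivors. Then every $E$ with $J_x(E)>L/k$ is cheap for $(\bK,x)$. Define $J'$ from $\bK'$ in the same way.

Suppose that $J_x(\Gamma(y))>L/k$ and $J'_y(\Gamma(x))>L/k$. Let $X_0,\dots,X_t$ be the steered walk from $x$ to $\Gamma(y)$ for $\bK$, with prices $\tau_1,\dots,\tau_t$. Independently, let $Y_0,\dots,Y_t$ be the steered walk from $y$ to $\Gamma(x)$ for $\bK'$, with prices $\tau'_1,\dots,\tau'_t$. For $1\le j\le t$, consider the event
\[
\mathcal E_j:\qquad X_j\in\Gamma(Y_{t-j})\quad\text{and}\quad Y_{t+1-j}\in\Gamma(X_{j-1}).
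\]
One of these events always occurs. Indeed, $X_t\in\Gamma(Y_0)$, so there is a least $j\ge1$ with $X_j\in\Gamma(Y_{t-j})$. If $j=1$, the second condition holds because $Y_t\in\Gamma(x)$. If $j>1$, it follows from the minimality of $j$ and the completeness of $\Gamma$.

Now condition on $X_{j-1}=u$ and $Y_{t-j}=v$. By compatibility, one of $K^j_u(\Gamma(v))$ and $K'^{\,t+1-j}_v(\Gamma(u))$ is at most $\delta$. Hence $\Pr[\mathcal E_j]\le\delta\,\E[\tau_j+\tau'_{t+1-j}]$. Summing over $j$ gives $1\le24\delta k\ln(2k)$, a contradiction.
\end{proof}

\begin{lemma}[Long walks]\label{lem:long}
There is $\delta_0\ge\psi(N)^{-O(1)}$, depending only on $N$, with the following property. If a sequence $\bK$ of length $1\le t\le2^h$ is $\delta_0$-compatible with itself, then no $x$ satisfies $R(\bK,x)\subseteq\Gamma(x)$.
\end{lemma}

\begin{proof}
Put $m=\lceil\psi(N)\rceil$ and $\ell=\lceil h/\log_2m\rceil=O(\sqrt{L/\ln L})$. For $0\le i\le\ell$, put
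\[
k_i=m\lceil L^2\rceil^{\ell-i},\qquad\delta_i=L/k_i .
\]
Then $\ln k_0=O(\sqrt{L\ln L})$, so $\delta_0$ has the required size. For large $N$, we have $k_i\ge m>L$, and for $i\ge1$,
\[
24\delta_{i-1}k_i\ln(2k_i)\le24\ln(2k_0)/L<1 .
\]

We show by induction on $i$ that two $\delta_0$-compatible sequences of length between $1$ and $m^i$ have $\delta_i$-compatible compressions. For $i=0$, take the kernels themselves. For $i\ge1$, cut the first sequence into $r\le m$ consecutive blocks of length at most $m^{i-1}$. Cut the second into blocks of the same lengths, in reverse order. Block $j$ of the first sequence and block $r+1-j$ of the second are $\delta_0$-compatible. Compress each such pair by induction. This yields two $\delta_{i-1}$-compatible sequences of length $r\le k_i$, to which Lemma~\ref{lem:compress} applies. The resulting kernels also compress the original sequences.

Since $m^\ell\ge2^h$, the sequence $\bK$ has two compressions $J,J'$ that form an $(L/m)$-compatible pair. If $R(\bK,x)\subseteq\Gamma(x)$, then $J_x(\Gamma(x))=J'_x(\Gamma(x))=1>L/m$, which is impossible.
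\end{proof}

\paragraph{Long sequences must return.}
Define a distribution $\omega$ on pairs of integers $0\le a<b<2^h$ as follows. Choose a level $i\in\{1,\dots,h\}$ uniformly. Choose uniformly one of the $2^{h-i}$ blocks $\{r2^i,\dots,(r+1)2^i-1\}$. Finally, choose $a$ uniformly from its first half and, independently, $b$ uniformly from its second half. The next lemma uses a standard argument of averaging over scales; compare~\cite{Dru13}.

\begin{lemma}\label{lem:return}
Every sequence $x_0,\dots,x_{2^h-1}$ in $W$ satisfies $\Pr_{(a,b)\sim\omega}[x_b\in\Gamma(x_a)]\ge1/4$.
\end{lemma}

\begin{proof}
For a block, let $d$ be the total variation distance between the empirical distributions of the sequence on its two halves. If $a,a'$ are independent and uniform in the first half, then completeness and symmetry give $\Pr[x_{a'}\in\Gamma(x_a)]\ge1/2$. Thus, conditional on the block, the probability in the statement is at least $1/2-d$.

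The entropy of the block's empirical distribution exceeds the average entropy of its halves by the average relative entropy of a half with respect to the block. By Pinsker's inequality, this excess is at least $2(d/2)^2=d^2/2$. Average over the blocks at each level, and sum over the levels. The excesses telescope to the entropy of the empirical distribution of the whole sequence, which is at most $L$. Hence $\E[d^2]\le2L/h\le1/16$, and so $\E[d]\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
Put $g=\lfloor10hL\rfloor+1$ and $\theta=1/(2hg)$. Then $\theta\delta_0\ge\psi(N)^{-O(1)}$. It therefore suffices to derive a contradiction from the assumption that $(\mu,\mu)$ is $\theta\delta_0$-compatible.

For $y\in W$, define
\[
B_0(y)=\Gamma(y),\qquad B_t(y)=\{u\in W:\mu_u(B_{t-1}(y))>\theta\}.
\]
We claim that
\begin{equation}\label{eq:safe}
y\notin B_t(y)\qquad\text{for all $y\in W$ and $1\le t\le2^h$.}
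\end{equation}
Suppose that $y\in B_t(y)$. For $1\le j\le t$, let $K^j_u$ be $\mu_u$ conditioned on $B_{t-j}(y)$ if $u\in B_{t-j+1}(y)$, and let $K^j_u=\mu_u$ otherwise. In both cases $K_u^j\le\mu_u/\theta$, so this sequence $\bK$ is $\delta_0$-compatible with itself. But $R(\bK,y)\subseteq\Gamma(y)$, contrary to Lemma~\ref{lem:long}. This proves~\eqref{eq:safe}.

We now construct a sequence $x_0,\dots,x_{2^h-1}$ that violates Lemma~\ref{lem:return}. A pair $a<b$ is \emph{alive} at a time $j\in[a,b]$ if $x_j\notin B_{b-j}(x_a)$. By~\eqref{eq:safe}, every pair is alive at time $a$. It is alive at time $b$ exactly when $x_b\notin\Gamma(x_a)$.

A \emph{segment} is an interval $[r2^i,(r+1)2^i]$ with integers $r\ge0$ and $0\le i<h$. The maximal segments contained in $[a,b]$ cover it, have disjoint interiors, and number at most $2h$. Call them the \emph{pieces} of $(a,b)$.

Choose $x_0$ arbitrarily. Once $x_0,\dots,x_j$ are chosen, do the following for each segment $I=[j,j']$ that starts at $j$. Let $\mathcal A_I$ be the set of pairs that have $I$ as a piece and are alive at time $j$. Say that $v\in W$ \emph{kills} $(a,b)\in\mathcal A_I$ if $v\in B_{b-j'}(x_a)$. Select at most $g$ pairs from $\mathcal A_I$ so that every $v$ that kills pairs of total $\omega$-weight more than $\omega(\mathcal A_I)/(10h)$ kills a selected pair. If $\omega(\mathcal A_I)=0$, select nothing. Otherwise, $g$ independent samples from $\omega$ conditioned on $\mathcal A_I$ fail with probability at most $Ne^{-g/(10h)}<1$, so a selection exists. We keep the selected pairs alive throughout $I$.

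To see that this is possible, consider the choice of $x_{j+1}$. Exactly $h$ segments contain $[j,j+1]$, so at most $hg$ pairs must be kept alive at this step. By induction, each such pair $(a,b)$ is alive at time $j$, which means that $\mu_{x_j}(B_{b-j-1}(x_a))\le\theta$. As $hg\theta=1/2$, some point avoids all these sets, and we take it as $x_{j+1}$.

At the end of a segment $I=[j,j']$, the point $x_{j'}$ kills no selected pair. It therefore kills weight at most $\omega(\mathcal A_I)/(10h)$. Every pair with $x_b\in\Gamma(x_a)$ is alive at the start of one of its pieces and not alive at the end of that piece. Consequently,
\[
\Pr_{(a,b)\sim\omega}[x_b\in\Gamma(x_a)]\le\sum_I\frac{\omega(\mathcal A_I)}{10h}\le\frac{2h}{10h}=\frac15 ,
\]
contradicting Lemma~\ref{lem:return}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:large}: crossing for large sets}

\begin{proof}
Put $N=\lceil\beta^{-5}\rceil$, and sample $w_1,\dots,w_N$ independently and uniformly from $W$. For fixed $i,j$, condition on $w_i,w_j$ and apply Hoeffding's inequality to the other samples. The conditioned samples affect any frequency by at most $2/N\le\beta^2$. By a union bound, except with probability $4N^2e^{-2(N-2)\beta^4}<1$, all the sets $U(w_i)$ and $U(w_i)\cap\Gamma(w_j)$ have sample frequency within $2\beta^2$ of their density in $W$. Fix such a sample.

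The sets $\Gamma'(i)=\{j:w_j\in\Gamma(w_i)\}$ form a complete relation on $\{1,\dots,N\}$. Let $d_i\ge\beta/4$ be the density of $U(w_i)$. For $\beta\le1/16$, its sample frequency is at least $d_i/2$. Let $\mu_i$ be uniform on $\{j:w_j\in U(w_i)\}$, and put $\rho_{ij}=|U(w_i)\cap\Gamma(w_j)|/|U(w_i)|$. Then
\[
\mu_i(\Gamma'(j))\le\frac{d_i\rho_{ij}+2\beta^2}{d_i/2}\le2\rho_{ij}+16\beta .
\]
By Theorem~\ref{thm:crossing}, there are $i,j$ with $\rho_{ij},\rho_{ji}\ge(\psi(N)^{-C}-16\beta)/2$. For small $\beta$, we have $\psi(N)\le\psi(1/\beta)^3$, and this lower bound is at least $\psi(1/\beta)^{-3C}/4\ge1/F$. Take $x=w_i$ and $y=w_j$.
\end{proof}

\section{Concluding Remarks}\label{s:conclusion}

The deterministic query complexity of finding a king lies between $\Omega(n^{4/3})$ and $n^{7/5+o(1)}$. We have neither attained the lower exponent nor shown that it is unattainable. By Theorem~\ref{thm:approx}, a lower bound of $n^{4/3+c}$ with $c>0$ cannot come from an adversary that also hides every $(1-\varepsilon)$-king for some $\varepsilon=n^{-o(1)}$.

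\subsection*{A potential route towards exponent $4/3$}

The loss in our argument comes from the size of the panel. It must contain about $1/p$ vertices of every possible uncovered set of density $\beta$, and each of its members may win about $1/p$ duels.

Suppose that, after $n^{4/3+o(1)}$ queries, one could name a set $Q$ of $n^{2/3+o(1)}$ vertices with the following property. Whenever each $x\in Q$ is assigned a set $U(x)\subseteq V$ of size at least $n^{2/3+o(1)}$, there are $x,y\in Q$ whose known out-neighbourhoods cover an $n^{-2/3-o(1)}$ fraction of $U(y)$ and of $U(x)$, respectively. Our second and third phases would then find a king with $n^{4/3+o(1)}$ queries. We do not know whether such a set can be found.

Two further questions remain. Can $\psi(N)^{C}$ in the crossing theorem be replaced by a power of $\ln N$? And can our bounds be achieved in running time as well as in queries? We choose the template graph and the panel by exhaustive search.

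\end{document}
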